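\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dG}{{\check G}}
\newcommand{\dL}{{\check L}}
\newcommand{\dT}{{\check T}}
\newcommand{\dZ}{{\check Z}}
\newcommand{\dB}{{\check B}}
\newcommand{\dN}{{\check N}}
\newcommand{\dg}{\check{\mathfrak g}}
\newcommand{\dz}{\check{\mathfrak z}}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fX}{\mathfrak X}
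\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\len}{len}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\title{Affine Springer fibers, Hodge modules and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a simple group of adjoint type and $\kappa\in\pi_1(G)$. We consider the multiplicative affine Springer fibers of a generic homogeneous element of class $\kappa$. We show that their equivariant homology, with coefficients in Satake sheaves, is the Rees module of the Hodge filtration on a cuspidally induced $D$-module for the Langlands dual group. For $\kappa=0$ this realizes the functions on the normalized isospectral commuting variety topologically. For $\mathrm{PGL}_N$ the two sides are multiplicative forms of objects whose characters were compared by Boixeda Alvarez, Hameister and Ma. The proof uses the derived Satake equivalence and a rigidity argument in place of a shuffle theorem.
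\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a complex simple group of adjoint type, $\dG$ its Langlands dual, and $\kappa\in\pi_1(G)=X^*(Z(\dG))$. The class $\kappa$ singles out dual Levi subgroups $L$ and $\dL$, with connected centers $Z$ and $\dZ$. It gives rise to three objects:
\begin{enumerate}
\item For each representation $V$ of $\dG$, the equivariant homology $\HH(V)$ of a multiplicative affine Springer fiber for $G$, with coefficients in the Satake sheaf of $V$.
\item A simple Hodge module $\cM_\kappa$ on $\dG\times\dZ$, built from a cuspidal local system on $\dL$ with central character $\kappa$.
\item A Cohen--Macaulay sheaf $\gr^F\cM_\kappa$ on a variety of commuting pairs in $\dG\times\dg$.
\end{enumerate}

In type $A$, Boixeda Alvarez, Hameister and Ma \cite{BHM} proved that Lie algebra versions of these objects have equal characters. Their theorem extends the coprime case, which was conjectured in \cite{GORS} and rests on \cite{Hi,OY,Ma} among other works. They compute each character separately, and the answers are matched by a shuffle theorem of Kim and Oh \cite{KO}. This gives no map between the two sides, and it uses combinatorics special to type $A$.

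We show that the relation between the two sides comes from Langlands duality, and that it holds for every $G$ as an isomorphism of modules.

\begin{thm}[Informal version of Theorem \ref{main}]
For all $G$ and $\kappa$, the groups (1) are the multiplicity spaces of the Rees module of (2). The homological degree is the Hodge filtration, and forgetting loop rotation gives (3).
\end{thm}

\subsection{Multiplicative affine Springer fibers}
Put $K=\C(\!(t)\!)$, $\cO=\C[\![t]\!]$ and $\Gr=G_K/G_\cO$. In \S\ref{s:setup} we attach to $\kappa$ a generic homogeneous element $\gamma\in G_K$. For $\kappa=0$ it is a regular semisimple element of $G(\C)$. For $\mathrm{PGL}_N$ and $\kappa=M\bmod N$ it is the element of slope $M/N$ used in \cite{BHM}.

Let $\cS_V^\gamma$ be the pullback of the Satake sheaf of $V$ along $g\mapsto g^{-1}\gamma g$. If $V$ is irreducible of highest weight $\lambda$, its support is the multiplicative affine Springer fiber \cite{KV,Chi}
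\[
\{g\in\Gr\mid g^{-1}\gamma g\in\overline{G_\cO t^\lambda G_\cO}\}.
\]
The group $\HH(V)$ is the homology of $\cS^\gamma_V$, equivariant for $Z$ and for a twisted loop rotation with parameter $\hbar$. The lattice $\Lambda=X^*(\dZ)$ acts on it through the centralizer of $\gamma$. Together with the equivariant parameters, $\Lambda$ generates the algebra $D_\hbar(\dZ)$ of asymptotic differential operators.

\subsection{The Hodge module on the dual group}
Let $Y\subset\dG\times\dZ$ consist of the pairs $(x,z)$ with $x$ regular and its semisimple part conjugate to $z$. The module $\cM_\kappa$ is the minimal extension of a rank one local system on $Y$. For $\kappa=0$ it is the group form of the Harish-Chandra module of Hotta and Kashiwara \cite{HK}. For $\mathrm{SL}_N$ it is the group form of the module proposed in the last remark of \cite{BHM}.

\begin{thm}[= Theorem \ref{main} and Proposition \ref{monodromy}]\label{intro}
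After twisting the action of $\Lambda$ by a character, there are isomorphisms of graded $D_\hbar(\dZ)$-modules
\[
\HH(V)\cong\bigoplus_{p}\Hom_{\dG}(V,F_p\cM_\kappa),
\]
natural for all equivariant Ext classes between Satake sheaves. Monodromy in $\gamma$ corresponds to the Springer action of $N_{\dG}(\dL)/\dL$, up to a character of the braid group. No twist of $\Lambda$ is needed if $\kappa=0$ or $G=\mathrm{PGL}_N$.
\end{thm}

\subsection{Commuting varieties}
At $\hbar=0$ the $Z$-equivariant homology groups assemble into a Cohen--Macaulay module of rank one on an irreducible variety of commuting pairs (Corollary \ref{cm}). For $\kappa=0$ this variety is the isospectral commuting variety
\[
\fX=\overline{\{(gzg^{-1},\,g\cdot\zeta,\,z,\,\zeta)\mid g\in\dG,\ z\in\dT,\ \zeta\in\check\ft\}}\subset\dG\times\dg\times\dT\times\check\ft .
\]
Combining Theorem \ref{intro} with a theorem of Ginzburg \cite{G2} gives the following.

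\begin{thm}[= Corollary \ref{iso}]
If $\gamma\in T$ is regular, then $H^T(\Gr,\cS_V^\gamma)\cong\Hom_{\dG}(V,\C[\fX_{\rm norm}])$ as graded $\C[\dT\times\check\ft]$-modules.
\end{thm}

\subsection{Type $A$ and earlier work}
Take $G=\mathrm{PGL}_N$, $\kappa=M\bmod N$ and $V=(\C^N)^{\otimes M}$. Then $\cS_V^\gamma$ computes the homology of the space of lattice chains $\ell_0\supset\dots\supset\ell_M=\gamma\ell_0$ in $K^N$, taken up to homothety. View $K^N$ as an $M$-dimensional space over $\C(\!(\gamma)\!)$. The chains then form the Iwahori affine Springer fiber of the operator $t$, which has slope $N/M$. On the other side, $\Hom_{\dG}(V,-)$ is the Calaque--Enriquez--Etingof functor used in \cite{BHM}. So the exchange of $M$ and $N$ in that paper appears here as the exchange of $t$ and $\gamma$.

Sheaves on Hilbert schemes and on partial resolutions of commuting varieties were attached to additive affine Springer fibers in \cite{Ki,BL,GKO}. A Langlands duality between conjugation on the loop group and the commuting stack is studied in \cite{BNP,LNY}. Hodge modules are related to the commuting stack in \cite{G2,Ma,BLM}.

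Several of our tools are borrowed. The paving in \S\ref{s:parity} adapts that of \cite{GKM}. Lemma \ref{clozel} is a case of Clozel's formula for compact traces \cite{Cl}. The rotation in \S\ref{s:dmod} is the analogue of the partial Frobenius behind the operators of V.~Lafforgue and Xiao--Zhu; see \cite{Zhu}. The passage from central Harish-Chandra bimodules to $D$-modules is from \cite{BFO}, and its combination with derived Satake appears in \cite{BG}. What is new is the identification of the resulting $D$-module and of its filtration.

\subsection{Possible extensions}
We do not construct an analogue of the Hikita filtration, so our theorem does not contain the bigraded identity of \cite{BHM}. We also reach only the cuspidal local systems that live on regular unipotent classes. It would be interesting to obtain the other cuspidal data from cuspidal character sheaves on parahoric subgroups of $G_K$.

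\subsection{Organization of the paper}
Part 1 concerns $G$. We define $\HH(V)$ in \S\ref{s:setup}, prove parity vanishing in \S\ref{s:parity}, and compute ranks in \S\ref{s:ranks}. In \S\ref{s:dmod} we assemble the $\HH(V)$ into a filtered $D$-module $\cH$. Part 2 concerns $\dG$. In \S\ref{s:hodge} we compute the same ranks for $\cM_\kappa$. In \S\ref{s:compare} we show that the ranks and a constraint on singular support force $\cH\cong\cM_\kappa$.

\part{Constructible side}

\section{Homogeneous elements}\label{s:setup}

\subsection{The Levi subgroup}
Fix a maximal torus $T\subset G$ with Weyl group $W$. Put $X=X_*(T)=X^*(\dT)$ and $\ft=X\otimes\C$, with an invariant form. Let $\alpha_i\in X$ be the simple roots of $\dG$, and let $\hgt$ be the linear function equal to $1$ on each of them. Write
\[
b=\sum_i a_i\alpha_i\in X,\qquad 0\le a_i<1,
\]
for the unique representative of $\kappa$ of this form. Put $J=\{\alpha_i\mid a_i\neq0\}$, and let $L$, $\dL$ be the standard Levi subgroups given by $J$. The tori $Z=Z(L)$ and $\dZ=Z(\dL)^\circ$ have the same dimension $r$.

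For $\alpha_i\in J$, the number $a_i$ is the pairing of $b$ with a fundamental weight of $L$. An irreducible root system not of type $A$ has a fundamental weight in its root lattice, and that $a_i$ would be an integer. Hence $L/Z=\prod_j\mathrm{PGL}_{n_j}$. On the $j$-th factor $b$ generates the fundamental group, and the $a_i$ are a permutation of $1/n_j,\dots,(n_j-1)/n_j$. In particular $\hgt b=|J|/2$.

Let $\Gamma$ be the torsion subgroup of $\pi_1(L)=X/\Z J=X^*(Z(\dL))$. It contains $b$ and embeds in $\pi_1(G)$. Dually,
\begin{equation}\label{center}
Z(\dL)=Z(\dG)\cdot\dZ .
\end{equation}
Put $\Lambda=\pi_1(L)/\Gamma=X^*(\dZ)$. It is the image of $X$ under the orthogonal projection $\mathrm{pr}\colon\ft\to\fz=\mathrm{Lie}\,Z$.

\subsection{The element $\gamma$}
The matrix $u_j=\sum_i E_{i,i+1}+tE_{n_j,1}$ has order $n_j$ in $\mathrm{PGL}_{n_j}(K)$. Let $\cA\subset L(\C[t^{\pm1}])$ be the preimage of $\prod_j\langle u_j\rangle$. It lies in a maximal torus of $L$ over $K$, so it is abelian. It normalizes $T$, and $\cA/Z=\pi_1(L)$. Let $\cA_b$ be the component labeled by $b$, and let $o$ be the order of $b$ in $\pi_1(L)$.

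\begin{defn}
An element $\gamma\in\cA_b$ is \emph{generic} if no root of $G$ outside $L$ is trivial on $\gamma^o\in Z$. The generic elements form a dense open set $\cA_b^\circ$. We fix one of them.
\end{defn}

Identify the standard apartment with $\ft_{\mathbb R}\times\{1\}\subset\mathrm{Lie}(T\times\mathbb G_m^{\rm rot})$, and the $T$-fixed points of $\Gr$ with the lattice $X$ in it. The linear part of $\gamma$ is a Coxeter element of $L$. So its fixed locus in the apartment is $\xi_0+\fz_{\mathbb R}$, where $\xi_0\in\Q J$ is the barycenter of an alcove of $L/Z$.

Let $S\subset T\times\mathbb G_m^{\rm rot}$ be the torus with Lie algebra $\{(\zeta+\hbar\xi_0,\hbar)\mid\zeta\in\fz,\ \hbar\in\C\}$. It commutes with $\gamma$. The group $\cA$ normalizes $S$ and translates $\zeta$ by $\hbar\Lambda$. With $R=H_S^\bullet(\mathrm{pt})=\C[\fz][\hbar]$ we get
\[
R\rtimes\Lambda=D_\hbar(\dZ).
\]
Sign conventions affect this identification only by the inversion of $\dZ$. We fix that choice in Proposition \ref{axioms}.

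\subsection{Homology}
Let $\cS_V$ be the $G_\cO\rtimes\mathbb G_m^{\rm rot}$-equivariant perverse sheaf on $\Gr$ attached to a finite-dimensional representation $V$ of $\dG$. It defines a $G_K\rtimes\mathbb G_m^{\rm rot}$-equivariant complex $\cS_V(\ell,\ell')$ on $\Gr\times\Gr$, whose stalk at $(g,g')$ is that of $\cS_V$ at $g^{-1}g'$. Put $\cS_V^\gamma=\cS_V(\ell,\gamma\ell)$, the $*$-pullback to the graph of $\gamma$. For irreducible $V$ it vanishes unless $Z(\dG)$ acts on $V$ by $\kappa$.

For an $S$-equivariant complex $\cF$ put
\[
H^S(\Gr,\cF)=\varinjlim_P H^\bullet_S\bigl(P,\mathbb D(\cF|_P)\bigr),
\]
where $P$ runs over $S$-stable projective subvarieties. For a constant sheaf this is equivariant Borel--Moore homology, with degrees negated.

\begin{defn}
Put $\HH(V)=H^S(\Gr,\cS_V^\gamma)^\Gamma$, and let $\HH(V)_p$ be its part of degree $|J|+2p$. Write $\HH^Z(V)$ and $\mathrm H(V)$ for the $Z$-equivariant and non-equivariant versions.
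\end{defn}

Thus $\HH(V)$ is a graded $D_\hbar(\dZ)$-module, contravariant in $V$. Since $\Gamma$ permutes the components of $\Gr$ freely, taking invariants only discards repeated copies of the same group.

\section{Affine pavings}\label{s:parity}

\begin{lem}\label{bounded}
The support of $\cS_V^\gamma$ is a locally finite union of $X_*(Z)$-translates of one projective variety.
\end{lem}
\begin{proof}
Let $U$ be the unipotent radical of a parabolic with Levi $L$. Write a point of the support as $lv\,G_\cO$, with $l\in L_K$ and $v\in U_K$. It is moved a bounded distance by $\gamma$, hence by $\gamma^o$. As $\gamma^o$ is central in $L$, the element $v^{-1}\gamma^ov\gamma^{-o}$ is bounded. By genericity, $v\mapsto v^{-1}\gamma^ov\gamma^{-o}$ is an automorphism of the variety $U$. So $v$ is bounded, and therefore so is $l^{-1}\gamma l$.

In the building of $L/Z$, the image of $l$ is thus moved a bounded distance by the finite group generated by $\gamma$. It therefore lies at a bounded distance from the unique fixed point $\xi_0$. Hence $l$ is bounded modulo $X_*(Z)$. Finally, a bounded set meets only finitely many of its translates.
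\end{proof}

Choose a rational point $\xi\in\xi_0+\fz_{\mathbb R}$ on no wall. Its Iwahori subgroup $I$ is normalized by $\gamma$. Let $\sigma$ be a cocharacter of $S$ that is a positive multiple of $(\xi,1)$. The attracting sets of $\sigma$ on $\Gr$ and on the affine flag variety $\Fl$ are the $I$-orbits. For $\mu\in X$ put
\[
c_\mu(q)=\sum_i\dim H_c^i(I\mu,\cS_V^\gamma)\,q^{i/2}.
\]
Let $f_V=\sum_i\dim\mathcal H^i(\cS_V)\,q^{i/2}$. Over $\mathbb F_q(\!(t)\!)$ this is the spherical function whose Satake transform is the character of $V$ \cite{L1}. We view it as a function of two points of $\Gr(\mathbb F_q)$.

\begin{prop}\label{parity}
The group $H^i_c(I\mu,\cS_V^\gamma)$ vanishes unless $i\equiv|J|\bmod2$. The numbers $c_\mu(1)$ are bounded in terms of $V$, and
\[
c_\mu(q)=\sum_{\ell\in(I\mu)(\mathbb F_q)}f_V(\ell,\gamma\mu).
\]
As $\gamma$ varies, these groups form local systems on $\cA_b^\circ$.
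\end{prop}
\begin{proof}
Choose a $T$-fixed point $\dot\mu\in\Fl$ whose orbit $O=I\dot\mu$ maps isomorphically onto $I\mu$. Take a reduced word of length $k$ in the extended affine Weyl group. Let $\cY$ be the Bott--Samelson space of galleries of that type, with repetitions allowed, and let $e_0,e_1\colon\cY\to\Fl$ be the endpoint maps. We compare
\[
\cY'=\{e_0\in O,\ e_1=\gamma e_0\}\quad\text{and}\quad\cY''=\{e_0\in O,\ e_1=\gamma\dot\mu\}.
\]

The variety $e_0^{-1}(O)$ is an iterated $\mathbb P^1$-bundle over $O$. It is paved by the $\sigma$-attracting cells $\cY_g$ of its $2^k$ fixed points $g$. Each cell is $I$-stable, and $e_1$ maps it onto $Ie_1(g)$. So $\cY_g$ misses $\cY'$ and $\cY''$ unless $e_1(g)=\gamma\dot\mu$. Suppose that this equality holds. We claim that both intersections are smooth at $g$, of dimension $\dim\cY_g-\dim O$. As $\sigma$ contracts them to $g$, they are then affine spaces.

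For $\cY''$ the claim holds because $I$ is transitive on $\gamma O$. For $\cY'$, let $\mathfrak i=\mathrm{Lie}\,I$ and let $\mathfrak i'\subset\mathfrak i$ be the stabilizer of $\gamma\dot\mu$. On tangent vectors coming from $\mathfrak i$, the difference of the differentials of $e_1$ and $\gamma e_0$ is $1-\gamma\colon\mathfrak i\to\mathfrak i/\mathfrak i'$. We show that this map is onto.

The algebra $\mathfrak i'$ contains $\ft[\![t]\!]$, and $\gamma$ permutes the affine root spaces of $\mathfrak i$ in finite orbits. If the gradients in an orbit are not roots of $L$, then $1-\gamma^o$, and hence $1-\gamma$, is invertible on its span. Otherwise the sum of the affine roots in the orbit has a $\gamma$-invariant gradient in the span of the roots of $L$. This sum is therefore a constant, and it is positive at $\xi$. So one of the roots is positive on the alcove $\gamma\dot\mu$, and its root space lies in $\mathfrak i'$. Together with the image of $1-\gamma$, this root space spans the orbit. The claim follows. The same computation shows that, as $\gamma$ varies, the cells of $\cY'$ form affine space bundles over $\cA_b^\circ$.

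Put $\mathcal K=(e_0,e_1)_*\C$. We have shown that the restrictions of $\mathcal K$ to the graph of $\gamma|_O$ and to $O\times\{\gamma\dot\mu\}$ have even compactly supported cohomology. Their Poincar\'e polynomials both equal $\#\cY''(\mathbb F_q)$. This is also the sum of the Poincar\'e polynomials of the stalks of $\mathcal K$ over $O(\mathbb F_q)\times\{\gamma\dot\mu\}$.

By the decomposition theorem, $\mathcal K$ is the sum of $\mathrm{IC}_w[-k]$ and shifts of smaller IC sheaves. Parity, boundedness and local constancy pass to summands. The equalities of polynomials pass to $\mathrm{IC}_w$ by induction on $w$. If $V$ is irreducible of highest weight $\lambda\in\kappa$, the pullback of $\cS_V$ to $\Fl\times\Fl$ is some $\mathrm{IC}_w[-k+2\hgt\lambda]$. Finally $2\hgt\lambda\equiv2\hgt b=|J|\bmod2$.
\end{proof}

\begin{cor}\label{free}
The module $\HH(V)$ is free over $R$. One has $\HH^Z(V)=\HH(V)/\hbar$ and $\mathrm H(V)=\HH(V)\otimes_R\C$. The module $\HH^Z(V)$ is finitely generated and torsion-free over $\C[\Lambda][\fz]=\C[T^*\dZ]$.
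\end{cor}
\begin{proof}
By parity, the homology of a closed finite union of $I$-orbits is equivariantly formal, and inclusions of such unions induce split injections. This gives the first two assertions. By Lemma \ref{bounded} and the Mayer--Vietoris spectral sequence, $\mathrm H(V)$ is finitely generated over $\C[\Lambda]$. The graded Nakayama lemma gives finite generation of $\HH^Z(V)$.

Since $H^Z(\Gr,\cS_V^\gamma)$ is free over $\C[\fz]$, the localization theorem embeds it in $H^Z(\Gr_L,\cS_V^\gamma)\otimes\C(\fz)$. The latter is free over $\C(\fz)[\pi_1(L)]$, because $\pi_1(L)$ permutes the components of $\Gr_L$ simply transitively.
\end{proof}

\section{Ranks of the homology groups}\label{s:ranks}

Let $V[\nu]$ denote a weight space, and write $\rk$ for rank over $\C[\Lambda]=\C[\dZ]$. Put
\[
d_p(V)=\sum_{\beta\in\Z_{\ge0}J,\ \hgt\beta=p}\dim V[b+\beta].
\]

\begin{thm}\label{ranks}
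For all $p\in\Z$ one has $\rk\mathrm H(V)_p=d_p(V)$.
\end{thm}

In the next three lemmas we work over $k=\mathbb F_q(\!(t)\!)$, and hyperspecial subgroups have volume one. We replace $\gamma$ by any lift of its image in the extended affine Weyl group. An element is \emph{basic} if it is bounded modulo the center, that is, if its Newton point is central.

\begin{lem}\label{clozel}
Let $G'$ be a split reductive group, $V$ a representation of its dual, and $\theta\in\pi_1(G')$. The integral of $f_V$ over the basic elements of class $\theta$ is $\sum_\nu\dim V[\nu]\,q^{\hgt\nu}$. Here $\hgt$ vanishes on central coweights, and the sum is over the $\nu\in\theta$ that lie in $(\text{central})-\sum_i\Q_{\ge0}\alpha_i$.
\end{lem}
\begin{proof}
The integral over all elements of class $\theta$ is the same sum taken over all $\nu\in\theta$. Let $\nu'$ be a dominant non-central Newton point, with centralizer $L'$. The elements with this Newton point form the set $G'(k)\times^{L'(k)}L'(k)_{\nu'}$, where $L'(k)_{\nu'}$ consists of the basic elements of $L'(k)$ with Newton point $\nu'$. The relative Weyl discriminant has absolute value $q^{2\hgt\nu'}$ there. By Weyl integration and parabolic descent, these elements contribute $q^{\hgt\nu'}\int f_V^{L'}$, integrated over the part of $L'(k)_{\nu'}$ of class $\theta$. Here $f_V^{L'}$ corresponds to the restriction of $V$.

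By induction on the semisimple rank, this contribution is the sum of $\dim V[\nu]\,q^{\hgt\nu}$ over the $\nu\in\theta$ in $\nu'-\sum_{\alpha_i\perp\nu'}\Q_{\ge0}\alpha_i$. These are the weights whose nearest point in the dominant cone is $\nu'$. Subtracting all such terms leaves the weights whose nearest point is central.
\end{proof}

Put $I_L=I\cap L(k)$ and $c^L_\mu(q)=\sum_{\ell\in I_L\mu}f_V^L(\ell,\gamma\mu)$. This is invariant under the action of $\pi_1(L)$ on $\mu$.

\begin{lem}\label{levi}
The sum of $c_\mu^L(q)$ over the $\mu$ in one component of $\Gr_L$ is $\sum_pd_p(V)\,q^{-p-|J|/2}$.
\end{lem}
\begin{proof}
An element of $L(k)$ of class $b$ permutes cyclically the vertex types in each factor of the building of $L/Z$. So each of its fixed points is the barycenter of an alcove, and by convexity there is at most one. There is one exactly when the element is basic. Hence the basic elements of class $b$ form the disjoint union of the sets $g\gamma I_Lg^{-1}$, $g\in L^0/I_L$, where $L^0=\ker(L(k)\to\pi_1(L))$. The integral of $f_V^L$ over this union is
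\[
\sum_{\ell\in L^0/L(\mathbb F_q[\![t]\!])}\frac1{\mathrm{vol}\,I_L}\int_{I_L}f_V^L(\ell,\gamma i\ell)\,di=\sum_{\mu\in\Z J}c^L_\mu(q).
\]
Now apply Lemma \ref{clozel}, and act on the weights by the longest element of the Weyl group of $L$. The result is $\sum\dim V[\nu]\,q^{-\hgt\nu}$ over $(b+\Z J)\cap\Q_{\ge0}J=b+\Z_{\ge0}J$.
\end{proof}

\begin{lem}\label{descent}
Fix $\mu_0\in X$. If $\lambda\in X_*(Z)$ is far from all root hyperplanes not containing $\fz$, then $c_\mu=c_\mu^L$ for $\mu=t^\lambda\mu_0$.
\end{lem}
\begin{proof}
Choose opposite unipotent radicals $U,U^-$ for $L$ so that $t^{-\lambda}(I\cap U(k))t^\lambda$ is large and $t^{-\lambda}(I\cap U^-(k))t^\lambda$ is small. Then $I\cap U^-(k)$ fixes $\mu$, so $I\mu=(I\cap U(k))I_L\mu$. The support of $f_V(-,\gamma\mu)$ is the $t^\lambda$-translate of a fixed finite set. On it, $I\mu$ therefore agrees with $U(k)I_L\mu$.

Summing $f_V$ over $U(k)$-orbits gives $f_V^L$ times the square root of a modulus character. That character is evaluated on the torsion class $b\in\pi_1(L)$, where it equals $1$. Proposition \ref{parity} finishes the proof.
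\end{proof}

\begin{proof}[Proof of Theorem \ref{ranks}]
If $r=0$ then $L=G$, and this is Lemma \ref{levi}. Suppose $r>0$. Let $P_\rho\subset\Gr$ be the set of points at distance at most $\rho$ from $\xi$ in the building. It is a closed finite union of $I$-orbits. Put $n_\rho=\#\{\lambda\in\Lambda\mid|\lambda|\le\rho\}$.

If $c_\mu\ne0$, then $\mu$ lies in the support of $\cS_V^\gamma$, which is closed and $\sigma$-stable. By Lemma \ref{bounded}, such $\mu$ lie in finitely many $X_*(Z)$-orbits. Lemma \ref{descent} applies to all but $o(n_\rho)$ of the points of these orbits in $P_\rho$, and the $c_\mu(1)$ are bounded. By Lemma \ref{levi}, the non-equivariant homology of $\cS_V^\gamma|_{P_\rho}$ in degree $|J|+2p$ has dimension
\[
(|\Gamma|\,d_p(V)+o(1))\,n_\rho .
\]

Choose a splitting $\pi_1(L)=\Gamma\times\Lambda$. The homology of $\cS_V^\gamma$ in this degree contains a free $\C[\Lambda]$-module of rank $|\Gamma|\rk\mathrm H(V)_p$, with generators supported in some $P_{\rho_0}$. Their translates by $\lambda$ with $|\lambda|\le\rho-\rho_0$ are supported in $P_\rho$. Hence $\rk\mathrm H(V)_p\le d_p(V)$.

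It remains to compare the sums over $p$. Since $\HH^Z(V)$ is free over $\C[\fz]$, the sum $\sum_p\rk\mathrm H(V)_p$ is its rank over $\C[T^*\dZ]$. By localization and parity, this is up to sign the Euler characteristic of $\cS_V^\gamma$ on any one component of $\Gr_L$. Localizing Euler characteristics at the $\sigma$-fixed points, it equals $\sum c_\mu(1)$ over the $\mu$ in that component. Choose a component on which Lemma \ref{descent} applies to the finitely many relevant $\mu$. The sum is then $\sum_pd_p(V)$.
\end{proof}

\section{The $D$-module structure}\label{s:dmod}

Let $\mathsf U=U(\dg)$. By a Harish-Chandra bimodule we mean a $\mathsf U$-bimodule $\cN$ whose adjoint action integrates to $\dG$, with no finiteness condition. Write $\cN(V)=\Hom_{\dG}(V,\cN)$. The free bimodules $B_V=V\otimes\mathsf U$ satisfy $\Hom(B_V,\cN)=\cN(V)$, so they are compact projective generators. We use the following form of the derived Satake equivalence.

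\begin{thm}[{\cite[Theorems 2 and 5]{BF}}]\label{BF}
The group $\mathrm{Ext}^\bullet_{G_\cO\rtimes\mathbb G_m}(\cS_V,\cS_{V'})$ is the Rees module of $\Hom(B_V,B_{V'})$ for the PBW filtration, with $\hbar$ and $\dg$ in degree two. This identification respects composition and takes convolution to $\otimes_{\mathsf U}$. For $V=V'=\C$ it is the Harish-Chandra isomorphism.
\end{thm}

Below, $\dG$ acts on $\dG\times\dZ$ by conjugation on the first factor, and equivariant $D$-modules are strongly equivariant.

\begin{prop}\label{dmod}
There is an equivariant $D(\dG\times\dZ)$-module $\cH$, with an exhaustive $\dG$-stable filtration $E$ compatible with the order filtration, such that $\HH(V)=\bigoplus_pE_p\cH(V)$. This identification is $D_\hbar(\dZ)$-linear and natural for the Ext classes of Theorem \ref{BF}.
\end{prop}
\begin{proof}
By Theorem \ref{BF}, $B_V\mapsto\HH(V)/(\hbar-1)$ is a contravariant linear functor on free bimodules. It is therefore represented by a Harish-Chandra bimodule $\cH$, with a commuting action of $D(\dZ)$. Since $\HH(V)$ has no $\hbar$-torsion, it is the Rees module of a filtration $E$ on $\cH(V)$. The action of $\dg$ comes from Ext classes of degree two, so it maps $E_p$ to $E_{p+1}$. It remains to construct the action of $\C[\dG]$.

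By proper base change, $\HH(V\otimes V')$ is computed on $\Gr\times\Gr$ by the complex $\cS_V(\ell_0,\ell_1)\otimes\cS_{V'}(\ell_1,\gamma\ell_0)$. The automorphism $(\ell_0,\ell_1)\mapsto(\ell_1,\gamma\ell_0)$ and the equivariance of $\cS_V(\ell_0,\ell_1)$ under $\gamma$ give a graded isomorphism
\[
\tau_{V,V'}\colon\HH(V\otimes V')\to\HH(V'\otimes V).
\]
It is $D_\hbar(\dZ)$-linear, because $\gamma$ commutes with $\cA$ and $S$. It is natural for Ext classes in each variable. On $\Gr^3$, rotating the first factor and then the second is the same as rotating their product. Thus
\begin{equation}\label{cocycle}
\tau_{V\otimes V',V''}=\tau_{V',V''\otimes V}\circ\tau_{V,V'\otimes V''}.
\end{equation}

The bimodule $B_{V^*}$ is both a left and a right dual of $B_V$. By adjunction and the Yoneda lemma, $\tau_{-,V^*}$ is an isomorphism of bimodules
\[
x_V\colon\cH\otimes_{\mathsf U}B_V\to B_V\otimes_{\mathsf U}\cH .
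\]
It is natural for maps of representations. It is also natural for the multiplication map $m\colon B_{\dg}\to\mathsf U$, because the left and right transposes of $m$ agree. Indeed, both are invariants in $\dg^*\otimes\mathsf U_{\le1}$ with the same symbol.

Both sides of $x_V$ are $V\otimes\cH$ as vector spaces. By naturality, the matrix entries of the $x_V$ define a linear map $\C[\dG]\to\mathrm{End}\,\cH$. By \eqref{cocycle} it is an algebra map. It preserves $E$, since $\tau$ and the duality maps have degree zero.

For $a\in\dg$, let $a_{\rm l},a_{\rm r}$ be the left and right actions on $\cH$, and $a_V$ the action on $V$. That $x_V$ is a map of bimodules means
\[
[a_{\rm l},x_V]=-a_Vx_V,\qquad[a_{\rm r},x_V]=-x_Va_V .
\]
The first relation makes $\cH$ a module over $\C[\dG]\rtimes\mathsf U=D(\dG)$. Naturality for $m$ says that $a_{\rm r}=(x_{\dg}\,a)_{\rm l}$, which is the relation between the left and right translation vector fields. So the adjoint action on $\cH$ is given by the conjugation vector fields, and $\cH$ is equivariant.
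\end{proof}

Use the invariant form to write points of $T^*(\dG\times\dZ)$ as $(x,y,z,\zeta)\in\dG\times\dg\times\dZ\times\dz$, where the covector is $(y,-\zeta)$. For $\zeta\in\fz$, let $\cH_\zeta$ be the fiber of the $\C[\fz]$-module $\cH$ at $\zeta$. It is a $D(\dG)$-module.

\begin{prop}\label{axioms}
The center of $\dG$ acts on $\cH$ by $\kappa$, and the following hold.
\begin{enumerate}
\item[(a)] Each $\gr^E\cH(V)$ is finitely generated and torsion-free over $\C[T^*\dZ]$.
\item[(b)] One has $E_{-1}=0$ and $\sum_p\rk\gr^E_p\cH(V)\,h^p=(1-h)^{-r}\sum_pd_p(V)h^p$.
\item[(c)] For $\varphi\in\C[\dg]^{\dG}$, the function $\varphi(y)-\varphi(\zeta)$ acts nilpotently on $\gr^E\cH(V)$.
\item[(d)] The center of $\mathsf U$ acts locally finitely on $\cH_\zeta$, with infinitesimal characters in $\pm(\xi_0+\zeta)+X$.
\end{enumerate}
\end{prop}
\begin{proof}
The central character was noted in \S\ref{s:setup}. Since $\gr^E\cH(V)=\HH^Z(V)$, parts (a) and (b) follow from Corollary \ref{free} and Theorem \ref{ranks}. In particular, the pieces of negative degree are torsion-free of rank zero, so they vanish.

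By Theorem \ref{BF}, the center of $\mathsf U$ acts by the characteristic classes of the tautological $G$-bundle on $\Gr$. The $Z$-equivariant class of $\varphi$ restricts to $\varphi(\zeta)$ at each $T$-fixed point. On $\Gr_L$ it therefore differs from $\varphi(\zeta)$ by an element of $H^{>0}(\Gr_L)\otimes\C[\fz]$, which acts locally nilpotently. Now (c) follows from (a) and the embedding in the proof of Corollary \ref{free}. Inversion of $\dZ$ replaces $\zeta$ by $-\zeta$, and we normalize $R\rtimes\Lambda=D_\hbar(\dZ)$ so that the sign is as stated.

For (d), filter the homology by closed unions of $I$-orbits. Each orbit contributes a free $R$-module of finite rank. A characteristic class acts on it by its value at the fixed point of the orbit, which is $\varphi(\zeta+\hbar\xi_0+\hbar\mu)$ for some $\mu\in X$.
\end{proof}

\part{Coherent side}

\section{The Hodge module $\cM_\kappa$}\label{s:hodge}

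\subsection{Definition}
Let $\chi\colon\dG\to\dT/W$ be the adjoint quotient. Put $\bar Y=\{(x,z)\in\dG\times\dZ\mid\chi(x)=\chi(z)\}$, and let $Y\subset\bar Y$ be the locus where $x$ is regular. Since $\dG$ is simply connected, $\chi$ is smooth on the regular elements, has a section there, and has one regular class in each fiber \cite{St}. So $Y\to\dZ$ is smooth, its fibers are orbits, and the stabilizers form a smooth group scheme. On $\dG^{\rm reg}\times\dZ$, the ideal of $Y$ is
\[
\cI=\bigl(f(x)-f(z)\mid f\in\C[\dG]^{\dG}\bigr).
\]

Let $\dB=\dT\dN$ be the positive Borel subgroup. The proper map $\pi\colon\tilde Y=\dG\times^{\dB}\dZ\dN\to\bar Y$ is an isomorphism over $Y$. For $\alpha_i\in J$, the simple root coordinate $\nu_i$ on $\dZ\dN$ is a $\dB$-semi-invariant of weight $-\alpha_i$. It does not vanish on regular elements. The multivalued function $\prod_i\nu_i^{-a_i}$ has the integral weight $b$. It therefore generates an equivariant rank one connection $\cL$ on $Y$, with finite monodromy and central character $\kappa$. Over generic $z$, this connection is induced from a cuspidal local system on the regular unipotent class of $\dL$.

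\begin{defn}
Let $\cM=\cM_\kappa$ be the minimal extension of $\cL$ to $\dG\times\dZ$, regarded as a complex summand of a pure Hodge module. We index its Hodge filtration so that $F_p\cM$ is the kernel of $\cI^{p+1}$ over $\dG^{\rm reg}\times\dZ$.
\end{defn}

\subsection{Ranks of the Hodge filtration}
Let $\cO(\mu)$ be the equivariant line bundle on $\tilde Y$ whose fiber has weight $\mu$. For every $z\in\dZ$,
\begin{equation}\label{euler}
\sum_i(-1)^i\dim\Hom_{\dG}\bigl(V,H^i(\dG\times^{\dB}z\dN,\cO(\mu))\bigr)=\dim V[\mu].
\end{equation}
Indeed, the left side is the Euler characteristic of the finite-dimensional complex $(\wedge^\bullet\check{\mathfrak n}^*\otimes\C[z\dN]\otimes V^*\otimes\C_\mu)^{\dT}$, and the characters of the first two factors cancel.

\begin{prop}\label{hodge}
One has $\sum_p\rk\gr^F_p\cM(V)\,h^p=(1-h)^{-r}\sum_pd_p(V)h^p$.
\end{prop}
\begin{proof}
Restrict to the open set of those $z$ with centralizer $\dL$. There the complement of $j\colon Y\to\tilde Y$ is the normal crossing divisor $\Delta=\{\prod\nu_i=0\}$. Since $0<a_i<1$, the connection $\cL$ is clean along $\Delta$. Hence $\cM=\pi_+j_+\cL$.

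The filtered module $j_+\cL$ is induced from the logarithmic connection $\cO(b)=\cO\cdot\prod\nu_i^{-a_i}$ \cite[\S3]{S2}, and the filtered direct image is strict \cite{S1}. The canonical bundles of $\tilde Y$ and $\dG\times\dZ$ are equivariantly trivial. So in equivariant $K$-theory
\[
[\gr_p^F\cM]=\sum_i(-1)^i\bigl[R\pi_*\bigl(\cO(b)\otimes\wedge^iT_{\tilde Y}(-\log\Delta)\otimes\mathrm{Sym}^{p-i}\pi^*T_{\dG\times\dZ}\bigr)\bigr].
\]
The class $\pi^*T_{\dG\times\dZ}-T_{\tilde Y}$ is trivial of rank $r+|J|$. Also $T_{\tilde Y}-T_{\tilde Y}(-\log\Delta)=\sum_{J}(\cO(\alpha_i)-1)$. Therefore
\[
\sum_p[\gr_p^F\cM]\,h^p=(1-h)^{-r}\sum_{\beta\in\Z_{\ge0}J}[R\pi_*\cO(b+\beta)]\,h^{\hgt\beta}.
\]
Now apply \eqref{euler}.
\end{proof}

The ranks of the multiplicity spaces also determine generic lengths. Fix $V_0\ne0$ with central character $\kappa$, and put $V_k=V_0\otimes\dg^{\otimes k}$.

\begin{lem}\label{growth}
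Let $\mathcal P\subset\cM$ be a $\dG$-stable coherent $\cO$-submodule, and let $\len\mathcal P$ be its length at the generic point of $\bar Y$. Then $\rk\mathcal P(V_k)/\dim V_k[b]$ tends to $\len\mathcal P$ as $k\to\infty$.
\end{lem}
\begin{proof}
Pass to the geometric generic point $z$ of $\dZ$. The sheaf $\mathcal P$ is supported on $\dG\times^{\dL}z\,\mathcal U$, where $\mathcal U$ is the unipotent cone of $\dL$. The group $K^{\dL}(\mathcal U)$ is spanned by direct images of line bundles from the Springer resolution \cite{Be}. So $[\mathcal P]=\sum m_\mu[R\pi_*\cO(\mu)]$ is a finite sum, with $\mu\in\kappa$ and $\sum m_\mu=\len\mathcal P$. By \eqref{euler}, $\rk\mathcal P(V_k)=\sum m_\mu\dim V_k[\mu]$.

The weights of $\dg$ define a symmetric aperiodic random walk on the root lattice. The local central limit theorem gives $\dim V_k[\mu]/\dim V_k[b]\to1$ for each $\mu\in\kappa$.
\end{proof}

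\section{Comparison of the two modules}\label{s:compare}

\subsection{The isomorphism}
The group $Z(\dG)\times\dZ$ acts on $\dG\times\dZ$ by translations. Translating $\cH$ does not change the actions of $\mathsf U$ and $\C[\fz]$, and it twists the action of $\Lambda$ by a character. It preserves Proposition \ref{axioms}.

\begin{thm}\label{main}
After translation by an element of $Z(\dG)\times\dZ$, there is an isomorphism of equivariant filtered $D$-modules $(\cH,E)\cong(\cM_\kappa,F)$.
\end{thm}

For $s\in Z(\dL)$ put $\bar Y_s=\{(x,z)\mid\chi(x)=\chi(sz)\}$. By \eqref{center} it is a translate of $\bar Y$.

\begin{lem}\label{ss}
Every finitely generated submodule $\cN\subset\cH$ is holonomic. Each component of its singular support is the conormal variety of some $\bar Y_s$.
\end{lem}
\begin{proof}
We do not yet know that $E$ is a good filtration, so we argue through the multiplicity spaces. Put $\mathsf D=D(\dG)^{\dG}\otimes D(\dZ)$. A $\dG$-stable good filtration on $\cN$ induces a good filtration of the $\mathsf D$-module $\cN(V)$. By Proposition \ref{axioms}(a), the filtration induced by $E$ is also good. So the two associated graded modules have the same support.

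Let $\Theta\subset\dT/W\times T^*\dZ$ be the closure of the image of $SS(\cN)$. It is the union of the supports of finitely many $\gr^E\cN(V)$. We obtain three facts.
\begin{enumerate}
\item[(i)] Every component of $\Theta$ dominates $T^*\dZ$, by torsion-freeness.
\item[(ii)] On $SS(\cN)$, the point $z$ determines $\chi(x)$ up to finitely many choices. Indeed, $\C[\dG]^{\dG}$ preserves the graded pieces of $\gr^E\cN(V)$. These are finite over $\C[\dZ]$, and finitely many of them generate.
\item[(iii)] On $SS(\cN)$, the semisimple part of $y$ is conjugate to $\zeta$, by Proposition \ref{axioms}(c).
\end{enumerate}
By equivariance, $x$ fixes $y$. For fixed $z$, the element $x$ lies in finitely many conjugacy classes, so the pairs $(x,y)$ have dimension at most $\dim\dG$. Each $y$ allows finitely many $\zeta$. Hence $\cN$ is holonomic, and each component $\Sigma$ of $SS(\cN)$ dominates $\dZ$.

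As $\Sigma$ is a conic Lagrangian, it is the conormal variety of its image $Y'$. Near a general point, $Y'$ is swept out by the conjugates of $(\phi(z)u,z)$. Here $\phi$ is an analytic map to the center of a connected reductive group $C\supset\dT$, the group $C$ is the centralizer of $\phi(z)$, and $u\in C$ is a fixed unipotent element. The conormal space consists of the pairs
\[
y\in\fz(\fc)\oplus[\fc,\fc]^u,\qquad\zeta=d\phi^*(y),
\]
and $d\phi^*$ kills the second summand. By (iii), that summand consists of nilpotent elements, so $u$ is distinguished in $C$. Also by (iii), $d\phi^*$ sends each element of $\fz(\fc)$ to a $W$-conjugate. It is therefore the restriction of a single element of $W$. After conjugating $C$, we have $\fz(\fc)\subset\dz$, and $d\phi$ is the orthogonal projection.

Suppose $\fz(\fc)=\dz$. Then $C\subset\dL$ has the same semisimple rank as $\dL$. Since $\dL$ is of type $A$, this forces $C=\dL$, and $u$ is regular. Moreover $\phi(z)=sz$ with $s\in Z(\dL)$. Thus $Y'=\bar Y_s$.

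If $\fz(\fc)\neq\dz$, then $\zeta$ stays in a proper subspace, and $\Sigma$ does not dominate $T^*\dZ$. By (i), every component of $\Theta$ therefore comes from a component of the first kind. So all of $SS(\cN)$ lies over a finite union of the $\bar Y_s$. On this union $\chi(x)$ determines $z$ up to finitely many choices. Hence $d\phi$ is injective for every $\Sigma$, and the second case does not occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: $\cH$ is simple.} Choose $V$ with $d=\sum_pd_p(V)>0$. For a subquotient $\cN$ of $\cH$, choose a good filtration $F'$ of the $\mathsf D$-module $\cN(V)$ and put
\[
e(\cN)=\lim_{p\to\infty}r!\,p^{-r}\rk F'_p\cN(V).
\]
This does not depend on $F'$, is additive in $\cN$, and can be computed over any dense open subset of $\dZ$. By Proposition \ref{axioms}(b), $e(\cH)=d$.

Let $\cN$ be a simple subquotient of a finitely generated submodule. By Lemma \ref{ss}, after a translation it is the minimal extension of an equivariant connection on the part of $Y$ above an open set $\Omega\subset\dZ$. For generic $z$ the stabilizers are products of $Z(\dL)$ with a connected unipotent group. By \eqref{center}, their component groups are generated by $Z(\dG)$, which acts by $\kappa$. So after shrinking $\Omega$, the connection is $\cL\otimes\cE$ for a connection $\cE$ on $\Omega$. Thus $\cN=\cM\otimes\cE$ over $\Omega$.

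Proposition \ref{hodge} gives $e(\cN)=d\cdot\mathrm{rank}\,\cE$. Hence every nonzero finitely generated submodule of $\cH$ is simple. So $\cH$ is simple, and $\cE$ has rank one. From now on we translate $\cH$ so that its support is $\bar Y$.

\smallskip
\emph{Step 2: $\cH\cong\cM\otimes\cE$ for a rank one connection $\cE$ on all of $\dZ$.} By Lemma \ref{ss}, $SS(\cH)$ is the conormal variety of $\bar Y$. By Kashiwara's equivalence, over $\dG^{\rm reg}\times\dZ$ the module $\cH$ is the direct image of a rank one connection on all of $Y$. Tensor this connection with $\cL^{-1}$. The stabilizers act trivially on the result over $\Omega$, hence everywhere, because they form a smooth group scheme. So the result descends to a connection $\cE$ on $\dZ$. Both $\cH$ and $\cM\otimes\cE$ are then the minimal extension of $\cL\otimes\cE$.

\smallskip
\emph{Step 3: $\cE$ is trivial.} The module $\cH_\zeta$ is the direct image of $\cM\otimes\cE\otimes z^{\pm\zeta}$ along the finite map $\bar Y\to\dG$, with a sign fixed by conventions. A finitely generated equivariant $D(\dG)$-module that is locally finite over the center of $\mathsf U$ is regular holonomic \cite{G1}; see also \cite[\S2.5]{BFO}. By Proposition \ref{axioms}(d), this applies to $\cH_\zeta$. So $\cE$ is regular, and $\cE=z^\eta$ for some $\eta\in\fz$.

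By \cite[\S4]{L2}, $\cH_\zeta$ is then parabolically induced from a cuspidal module on $\dL$ whose monodromy along $\dZ$ is that of $z^{\eta\pm\zeta}$. Parabolic induction preserves infinitesimal characters modulo $W\ltimes X$ \cite{L3,MV}. So, up to $\pm W$, the infinitesimal characters of $\cH_\zeta$ lie in $\eta\pm\zeta+\C J+X$. Comparing with Proposition \ref{axioms}(d), for each $\zeta$ there is $w\in\pm W$ with
\[
\mathrm{pr}\,w(\xi_0+\zeta)\equiv\eta\pm\zeta\pmod\Lambda .
\]
For fixed $w$, the solutions form a countable union of affine subspaces. So one $w$ works for all $\zeta$. Since $w$ is an isometry, it acts on $\fz$ by $\pm1$. It then preserves $\fz^\perp=\C J$, which contains $\xi_0$. Taking $\zeta=0$ gives $\eta\in\Lambda$. We may now identify $\cH=\cM$.

\smallskip
\emph{Step 4: $E=F$.} The module $\gr^F\cM$ is Cohen--Macaulay \cite[Lemme 5.1.13]{S1}. By Step 2 its support is irreducible. So it has no nonzero section supported over a proper closed subset of $\bar Y$. Let $\cM'$ be the stalk of $\cM$ at the generic point of $\bar Y$. It follows that $\cM\subset\cM'$ and
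\begin{equation}\label{saturated}
F_p\cM=\cM\cap F_p\cM'=\{v\in\cM\mid\cI^{p+1}v=0\}.
\end{equation}

The stalk $\cM'$ is a module of delta functions. As an $\cO$-module it has the simple socle $F_0\cM'$, which lies in every nonzero submodule. Since $E_0\ne0$, its stalk contains $F_0\cM'$. Applying operators of order at most $p$, the stalk of $E_p$ contains $F_p\cM'$.

By Propositions \ref{axioms}(b) and \ref{hodge}, $\rk E_p\cM(V)=\rk F_p\cM(V)$ for all $V$. Lemma \ref{growth} then gives $\len\mathcal P\le\len F_p\cM$ for every coherent $\dG$-stable $\mathcal P\subset E_p$. So the stalk of $E_p$ is exactly $F_p\cM'$. By \eqref{saturated}, $E_p\subset F_p$.

Finally, $F_p\cM(V)/E_p\cM(V)$ has rank zero over $\C[\dZ]$. It lies in $\cM(V)/E_p\cM(V)$, which is torsion-free by Proposition \ref{axioms}(a). Hence it vanishes.
\end{proof}

\subsection{Monodromy}
Put $\cW=N_G(L)/L=N_{\dG}(\dL)/\dL$. It acts on $\dZ$, and $\cM$ has a $\cW$-equivariant structure \cite[Theorem 9.2]{L2}. This is the Springer action.

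Let $\mathsf N$ be the normalizer of $\cA$ in $N_G(T)$. It preserves $\cA_b^\circ$, because $b$ is the only element of $\Gamma$ above $\kappa$, and it normalizes $S$. It also surjects onto $\cW$. Indeed, a representative preserving $J$ sends each $u_j$ to $u_{j'}^{\pm1}$ times a diagonal matrix, and such a product is $T$-conjugate to $u_{j'}^{\pm1}$. So the braid group $\mathrm{Br}=\pi_1([\cA_b^\circ/\mathsf N])$ surjects onto $\cW$.

\begin{prop}\label{monodromy}
The translation in Theorem \ref{main} commutes with $\cW$. The monodromy action of $\mathrm{Br}$ on $\cH$ is the Springer action multiplied by a character. If $\kappa=0$ or $G=\mathrm{PGL}_N$, the translation can be taken in $Z(\dG)$.
\end{prop}
\begin{proof}
By Proposition \ref{parity}, the groups $\HH(V)$ form $\mathsf N$-equivariant local systems on $\cA_b^\circ$. The constructions of \S\ref{s:dmod} are defined in this family. So $\mathrm{Br}$ acts on $\cH$, linearly over $D(\dG)$ and semilinearly over $D(\dZ)$ through $\cW$.

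In particular, the support $\bar Y_s$ of $\cH$ before translation is $\cW$-stable. For $w\in\cW$ there is thus $w'\in W$ with $s\cdot w(z)=w'(s)w'(z)$ for all $z\in\dZ$. Then $w'$ fixes $s$ and represents $w$. So $s\in Z(\dL)^{\cW}$, which proves the first assertion. The second follows from Schur's lemma, since $\cM$ is simple. In the two listed cases, $Z(\dL)^{\cW}=Z(\dG)$.
\end{proof}

\subsection{Commuting varieties}
We keep the translation of Theorem \ref{main}. Let $\fX_\kappa$ be the conormal variety of $\bar Y$. It is irreducible, and its points satisfy $x\cdot y=y$.

\begin{cor}\label{cm}
The sum $\bigoplus_VV\otimes\HH^Z(V)$ over irreducible $V$ is a finitely generated Cohen--Macaulay $\C[\fX_\kappa]$-module of rank one. An element of $\HH(V)/(\hbar-1)$ comes from $\HH(V)_p$ if and only if it is killed by $\cI^{p+1}$.
\end{cor}
\begin{proof}
The sum is $\gr^F\cM$. This module is Cohen--Macaulay and is generically a line bundle on $\fX_\kappa$, so it is killed by the ideal of $\fX_\kappa$. The second statement is \eqref{saturated}.
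\end{proof}

In particular, the operators $\C[\dG]^{\dG}$ act on $\HH^Z(V)$ through the lattice $\Lambda$. This is analogous to Yun's theorem on the spherical part of the affine Springer action \cite{Yun}.

\begin{cor}\label{iso}
If $\gamma\in T$ is regular, then $H^T(\Gr,\cS_V^\gamma)\cong\Hom_{\dG}(V,\C[\fX_{\rm norm}])$ as graded $\C[\dT\times\check\ft]$-modules.
\end{cor}
\begin{proof}
Here $\kappa=0$, $L=T$, $\Gamma=0$ and $\fX_\kappa=\fX$. The delta function of $Y$ generates $F_0\cM$ over $Y$, and it identifies $\gr^F\cM$ with a fractional ideal of $\C[\fX]$. We must show that this ideal is $\C[\fX_{\rm norm}]$. The question is local in the analytic topology of $\dG\times\dT$. Since $\bar Y$ is normal and $\bar Y\setminus Y$ has codimension at least two, it does not depend on the choice of generator.

Let $(x,z)\in\bar Y$. Conjugate so that $z$ is the semisimple part of $x$, and let $C$ be the centralizer of $z$. Near this point, the exponential map identifies $\dG\times\dT$ with $\dG\times^C(\fc\times\check\ft)$. It identifies $\cM$ with the module induced from the Harish-Chandra module of $\fc$. For that module the assertion is \cite[Theorem 1.3.3]{G2}.
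\end{proof}

\begin{ex}
Let $G=\mathrm{PGL}_2$, $\kappa=0$ and $V=\mathfrak{sl}_2$. In each component of $\Gr$, the sheaf $\cS_V^\gamma$ is a shifted constant sheaf on an infinite chain of projective lines. So $\HH^Z(V)$ is generated over $\C[z^{\pm1},\zeta]$ by the classes of a line and a point, with the relation $\zeta[\mathbb P^1]=(z^2-1)[\mathrm{pt}]$. Up to units, these classes correspond to the covariants $x-x^{-1}$ and $y$ on $\fX$, which satisfy $\zeta(x-x^{-1})=(z-z^{-1})y$.
\end{ex}

\begin{thebibliography}{GORS}
\bibitem[Be]{Be} R.~Bezrukavnikov, Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone, Represent. Theory 7 (2003).
\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, Mosc. Math. J. 8 (2008).
\bibitem[BFO]{BFO} R.~Bezrukavnikov, M.~Finkelberg, V.~Ostrik, Character $D$-modules via Drinfeld center of Harish-Chandra bimodules, Invent. Math. 188 (2012).
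\bibitem[BG]{BG} D.~Ben-Zvi, S.~Gunningham, Symmetries of categorical representations and the quantum Ng\^o action, arXiv:1712.01963.
\bibitem[BHM]{BHM} P.~Boixeda Alvarez, T.~Hameister, X.~Ma, Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case, arXiv:2611.14190.
\bibitem[BL]{BL} P.~Boixeda Alvarez, I.~Losev, Affine Springer fibers, Procesi bundles, and representations, Duke Math. J. 173 (2024).
\bibitem[BLM]{BLM} R.~Bezrukavnikov, I.~Losev, X.~Ma, On the elliptic Hall category, arXiv:2610.33992.
\bibitem[BNP]{BNP} D.~Ben-Zvi, D.~Nadler, A.~Preygel, A spectral incarnation of affine character sheaves, arXiv:1312.7163.
\bibitem[Chi]{Chi} J.~Chi, Geometry of Kottwitz--Viehmann varieties, arXiv:1805.08770.
\bibitem[Cl]{Cl} L.~Clozel, The fundamental lemma for stable base change, Duke Math. J. 61 (1990).
\bibitem[G1]{G1} V.~Ginzburg, Admissible modules on a symmetric space, Ast\'erisque 173--174 (1989).
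\bibitem[G2]{G2} V.~Ginzburg, Isospectral commuting variety, the Harish-Chandra $D$-module, and principal nilpotent pairs, Duke Math. J. 161 (2012).
\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz, R.~MacPherson, Purity of equivalued affine Springer fibers, Represent. Theory 10 (2006).
\bibitem[GKO]{GKO} E.~Gorsky, O.~Kivinen, A.~Oblomkov, The affine Springer fiber--sheaf correspondence, arXiv:2204.00303.
\bibitem[GORS]{GORS} E.~Gorsky, A.~Oblomkov, J.~Rasmussen, V.~Shende, Torus knots and the rational DAHA, Duke Math. J. 163 (2014).
\bibitem[Hi]{Hi} T.~Hikita, Affine Springer fibers of type $A$ and combinatorics of diagonal coinvariants, Adv. Math. 263 (2014).
\bibitem[HK]{HK} R.~Hotta, M.~Kashiwara, The invariant holonomic system on a semisimple Lie algebra, Invent. Math. 75 (1984).
\bibitem[Ki]{Ki} O.~Kivinen, Unramified affine Springer fibers and isospectral Hilbert schemes, arXiv:1808.02278.
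\bibitem[KO]{KO} D.~Kim, J.~Oh, The elliptic Hall algebra and the combinatorics of affine Springer fibers, arXiv:2611.14177.
\bibitem[KV]{KV} R.~Kottwitz, E.~Viehmann, Generalized affine Springer fibres, J. Inst. Math. Jussieu 11 (2012).
\bibitem[L1]{L1} G.~Lusztig, Singularities, character formulas, and a $q$-analog of weight multiplicities, Ast\'erisque 101--102 (1983).
\bibitem[L2]{L2} G.~Lusztig, Intersection cohomology complexes on a reductive group, Invent. Math. 75 (1984).
\bibitem[L3]{L3} G.~Lusztig, Character sheaves I, Adv. Math. 56 (1985).
\bibitem[LNY]{LNY} P.~Li, D.~Nadler, Z.~Yun, Functions on the commuting stack via Langlands duality, Ann. of Math. 200 (2024).
\bibitem[Ma]{Ma} X.~Ma, From Cherednik algebras to torus knot homology via cuspidal $D$-modules, preprint.
\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, Characteristic varieties of character sheaves, Invent. Math. 93 (1988).
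\bibitem[OY]{OY} A.~Oblomkov, Z.~Yun, Geometric representations of graded and rational Cherednik algebras, Adv. Math. 292 (2016).
\bibitem[S1]{S1} M.~Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).
\bibitem[S2]{S2} M.~Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).
\bibitem[St]{St} R.~Steinberg, Regular elements of semisimple algebraic groups, Publ. Math. IH\'ES 25 (1965).
\bibitem[Yun]{Yun} Z.~Yun, The spherical part of the local and global Springer actions, Math. Ann. 359 (2014).
\bibitem[Zhu]{Zhu} X.~Zhu, Geometric Satake, categorical traces, and arithmetic of Shimura varieties, arXiv:1810.07375.
\end{thebibliography}
\end{document}
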